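\documentclass[a4paper,10pt]{article}
\usepackage{amssymb,amsmath}

\newcommand{\x}{\mathbf{x}}
\newcommand{\y}{\mathbf{y}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\ep}{\varepsilon}
\newcommand{\codim}{\operatorname{codim}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}

\begin{document}
\title{Warning's Second Theorem for Systems of Quadratic Congruences}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $f_1(\x),\ldots,f_r(\x)\in\Z[\x]$ be polynomials of degree at most 2
in $\x=(x_1,\ldots,x_n)$, and let $m_1,\ldots,m_r$ be positive integers.
We ask how sparse the solutions of
\begin{equation}\label{cong}
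f_i(\x)\equiv 0\pmod{m_i}\qquad(1\le i\le r)
\end{equation}
can be, given that there is at least one. The solution set is periodic,
so it has a density in $\Z^n$.

The question comes from the study of rational points on intersections of
quadrics. Heath-Brown \cite{HB3} proved the Hasse principle and weak
approximation for nonsingular systems of three quadratic forms in
$n\ge19$ variables over a number field. He noted that only the real
places matter in this range, the conditions at the finite places being
automatic. For nonsingular systems of $r$ forms over $\Q$, the Hasse
principle was obtained for $n\ge9r$ by Rydin Myerson \cite{RM}, and for
$n\ge4r+1$ by Kim and Yeon \cite{KY}. The local theory has not kept pace.
Artin's conjecture would give a non-trivial $p$-adic zero whenever
$n>4r$. This holds for large $p$ by the Ax--Kochen theorem \cite{AK}, and
indeed as soon as the residue field has at least $(2r)^r$ elements, by
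Heath-Brown \cite{HBQ}. However the bounds of Leep \cite{leep} and Martin
\cite{martin}, which hold for all $p$, need about $2r^2$ variables.

Over a finite field $\F_q$ one has much more than the existence of a
non-trivial zero. Warning's second theorem \cite{warning} shows that if
$r$ polynomials of degree at most 2 have a common zero, then their common
zeros have density at least $q^{-2r}$. Neither homogeneity nor smoothness
is required, and the bound does not involve $n$. The same statement holds
over $\F_q[t]/(t^e)$, with $q^e$ in place of $q$, since each congruence
is then a set of $e$ quadratic equations in the coefficients. Modulo
$p^e$ this argument is destroyed by carrying. In extensions such as that
of Clark, Forrow and Schmitt \cite{CFS}, the degree of a congruence
modulo $p^e$ is weighted by $(p^e-1)/(p-1)$ rather than by $e$.

Our principal result is that Warning's theorem holds for quadratic
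congruences to arbitrary moduli, at the cost of an absolute constant in
the exponent.

\begin{theorem}\label{main}
Let $M=m_1\cdots m_r$. If the congruences (\ref{cong}) have a solution,
then their solutions have density at least $M^{-10}$. If $M$ is odd the
density is at least $M^{-9}$.
\end{theorem}

There is no implied constant, and no condition on $n$, on $r$, on the
coefficients or on the prime factors of $M$. The shape of the bound is
best possible, since $r$ anisotropic binary forms modulo $p$, in disjoint
sets of variables, give density exactly $M^{-2}$. One can also state the
result for rings.

\begin{corollary}\label{ring}
Let $R$ be any finite commutative ring. If $r$ polynomials of degree at
most 2 in $R[x_1,\ldots,x_n]$ have a common zero in $R^n$, then they have
at least $(\#R)^{n-10r}$ common zeros.
\end{corollary}

To illustrate the strength of this, take a system of quadratic forms over
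a $p$-adic field, and use the origin as the given zero. We shall see in
\S 5 that there is then a non-trivial zero once $n>20r$. Thus for
nonsingular systems over $\Q$ in this range the only obstruction to a
rational point is the real one, as in Heath-Brown's theorem for $r=3$.

We should say plainly what is not achieved. The exponent 2 in Theorem
\ref{main} would imply Artin's bound $4r$. We do not reach it, and we do
not know the best exponent. Nor do we reduce the number of variables in
the theorem of Kim and Yeon.

The main step is a criterion for nonsingular solubility modulo $p$. For
quadratic forms $\bQ=(Q_1,\ldots,Q_r)$ on a vector space $V$ over a field
$k$, and for $\lambda\in k^r$, we write $Q_\lambda=\sum\lambda_iQ_i$ and
\[B_\lambda(u,v)=Q_\lambda(u+v)-Q_\lambda(u)-Q_\lambda(v).\]

\begin{definition}
Subspaces $\Lambda\subseteq k^r$ and $U\subseteq V$ form a ``null pair''
if $B_\lambda(u,v)=0$ for all $\lambda\in\Lambda$ and $u,v\in U$. The
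system $\bQ$ is ``robust'' if $\codim U\ge4\dim\Lambda$ for every null
pair over the algebraic closure of $k$.
\end{definition}

\begin{theorem}\label{ff}
Let $p$ be any prime, and let $f_1,\ldots,f_r\in\F_p[\x]$ be polynomials
of degree at most 2 whose quadratic parts form a robust system. Then they
have at least $p^{n-3r}$ common zeros in $\F_p^n$ at which their Jacobian
matrix has rank $r$.
\end{theorem}

The linear and constant terms here are arbitrary, and the individual
forms may have bounded rank while $r$ tends to infinity. For fixed $p$,
estimating exponential sums in absolute value then gives an error term
exponentially larger than the main term. Our strategy is algebraic
instead. We show that the product of $(Q_1\cdots Q_r)^{p-1}$ with some
maximal minor of the Jacobian is non-zero modulo $(x_1^p,\ldots,x_n^p)$.
If this failed, a certain complex over a polynomial ring would have
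cohomology in low degree. We rule this out by examining the fibres of the
complex, which are governed by the ranks of the forms in the pencil.
Theorem \ref{main} then follows by induction, since a system which is not
robust can be simplified by passing to a sublattice of small index.

Several ideas are borrowed. Solving equations over $\F_p$ by showing that
such a product is non-zero is the approach of Alon, Linial and Meshulam
\cite{ALM} to the additive basis conjecture, which is the corresponding
problem for linear forms in variables taking the values 0 and 1. That
conjecture was recently settled by Yu for $p=3$, and by Keevash and by
Zhou in general (see \cite{ABC}), and these results suggested the shape
of Theorem \ref{ff}. Our complex is a matrix factorization in the sense
of Eisenbud \cite{eis}. Testing it fibre by fibre is the method of rank
and support varieties, as in Carlson \cite{carl} and Avramov and
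Buchweitz \cite{AB}. The passage to a sublattice is the minimization
procedure of Birch and Lewis \cite{BL} and Heath-Brown \cite{HBQ}.

In order to include $p=2$, the words ``rank'' and ``radical'' will always
refer to the bilinear form $B_\lambda$. Throughout \S\S 2--4 we work over
$k=\overline{\F}_p$.

\section{Null Pairs}

For a system $\bQ$ of $r$ forms on $V$, not necessarily linearly
independent, we put
\[\tau(\bQ)=\min\left\{r-\dim\Lambda+\tfrac14\codim U\right\},\]
the minimum being over all null pairs. Then $0\le\tau(\bQ)\le r$, and
$\bQ$ is robust precisely when $\tau(\bQ)=r$. A null pair for the
restriction of $\bQ$ to a subspace $U$ is also a null pair for $\bQ$,
whence
\begin{equation}\label{res}
\tau(\bQ|_U)\ge\tau(\bQ)-\tfrac14\codim U.
\end{equation}

Our first lemma is the tangent space argument used in \cite{HBQ}.

\begin{lemma}\label{strata}
Let $Y\subseteq k^r$ be closed and irreducible, and let $\rho$ be the
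largest rank of $B_\lambda$ for $\lambda\in Y$. Then
$\codim Y\ge\tau(\bQ)-\rho/4$.
\end{lemma}

Take $\lambda\in Y$ of rank $\rho$, and a basis $e_1,\ldots,e_n$ of $V$
whose last $n-\rho$ elements span the radical $U$ of $B_\lambda$. The
leading $\rho\times\rho$ block $C$ of the matrix of $B_\lambda$ is then
invertible, and the remaining entries vanish. For $j,l>\rho$ consider the
minor with rows $1,\ldots,\rho,j$ and columns $1,\ldots,\rho,l$, as a
polynomial function on $k^r$. It vanishes on $Y$, and its derivative at
$\lambda$ in the direction $\nu$ is $\det(C)B_\nu(e_j,e_l)$. Hence the
Zariski tangent space to $Y$ at $\lambda$ forms a null pair with $U$.
This space has dimension at least $\dim Y$, and the lemma follows.
\bigskip

Robustness is a condition over $k$, but only subspaces defined over
$\F_p$ give sublattices. We can descend to $\F_p$ if we give up a
factor 2.

\begin{lemma}\label{descent}
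Suppose that $\bQ$ is defined over $\F_p$ and is not robust. Then there
is a null pair $(\Lambda,U)$, defined over $\F_p$, for which
$\codim U<8\dim\Lambda$.
\end{lemma}

We use Kempf's method \cite{kempf}. Similar applications may be found in
Derksen \cite{derk}, and in Dietmann and Wooley \cite{DW}.

Choose bases $e_1,\ldots,e_n$ of $V$ and $\nu_1,\ldots,\nu_r$ of $k^r$,
and real numbers $w_j\ge0$ and $d_i\ge0$. These determine a pair of
filtrations
\[V(s)=\langle e_j:\,w_j\le s\rangle,\qquad
L(s)=\langle\nu_i:\,d_i>s\rangle\qquad(s\in\R).\]
We call the pair compatible if $B_\lambda(u,v)=0$ whenever $u\in V(s)$,
$v\in V(s')$ and $\lambda\in L(s+s')$. In terms of any bases which
describe the filtrations, this says that
\begin{equation}\label{cone}
d_i\le w_j+w_l\quad\mbox{whenever}\quad B_{\nu_i}(e_j,e_l)\ne0.
\end{equation}
The quantity
\[S=4\sum_id_i-\sum_jw_j-\sum_id_i^2-\sum_jw_j^2\]
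depends only on the filtrations.

For fixed bases the conditions (\ref{cone}) define a closed convex cone,
on which the strictly concave function $S$ attains its maximum at exactly
one point. Only finitely many cones occur as the bases vary, so $S$
attains a maximum over all compatible pairs. Any two filtrations of a
finite-dimensional space can be described using a single basis. Hence two
maximizing pairs lie in a common cone, and must coincide. Since $\bQ$ is
defined over $\F_p$, the maximizing pair is therefore fixed by Frobenius,
and its subspaces $V(s)$ and $L(s)$ are all defined over $\F_p$.

By hypothesis there is a null pair with $\codim U<4\dim\Lambda$. Take
bases extending bases of $U$ and $\Lambda$, and a small $\eta>0$. Set
$w_j=0$ for $e_j\in U$ and $w_j=\eta$ otherwise, and set $d_i=\eta$ for
$\nu_i\in\Lambda$ and $d_i=0$ otherwise. Then (\ref{cone}) holds and
$S>0$. Thus the maximizing pair also has $S>0$, and so
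\[\int_0^\infty\codim V(s)\,ds=\sum_jw_j<4\sum_id_i
=8\int_0^\infty\dim L(2s)\,ds.\]
Each $(L(2s),V(s))$ is a null pair defined over $\F_p$, and one of them
must satisfy the required inequality.

\section{A Family of Complexes}

In this section the vector spaces are graded by an integer which we call
the weight. A differential will be a linear map of square zero which
increases weights by $p$. If a differential on a finite-dimensional space
depends polynomially on parameters, then the dimension of its cohomology
in a given weight is upper semicontinuous in those parameters.

We need the following form of the acyclicity lemma of Peskine and Szpiro
\cite{PS}.

\begin{lemma}\label{acyc}
Let $E$ be a finite-dimensional graded space, let $T=k[z_1,\ldots,z_N]$
have weight zero, and let $\partial$ be a $T$-linear differential on
$E\otimes T$. For $z\in k^N$ let $w(z)$ be the least weight in which the
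specialization of $\partial$ at $z$ has non-zero cohomology, with
$w(z)=\infty$ if there is none. If $E\otimes T$ has non-zero cohomology
in weight $W$, then there is a non-empty irreducible closed set
$Y\subseteq k^N$ such that
\[w(z)+p\codim Y\le W\quad\mbox{for all }z\in Y.\]
\end{lemma}

We may suppose that $W$ is minimal. Let $Y$ be an irreducible component
of the support of $H^W(E\otimes T)$, of codimension $c$ say. Let $T_Y$ be
the local ring of $Y$, with regular parameters $y_1,\ldots,y_c$, and put
\[K_j=E\otimes T_Y/(y_1,\ldots,y_j).\]
We claim that $K_j$ has no cohomology in weights below $W-pj$, and that
$H^{W-pj}(K_j)$ is non-zero and of finite length. This is clear for
$j=0$. For the induction step we use the exact sequence
\[H^w(K_j)\longrightarrow H^w(K_{j+1})\longrightarrow H^{w+p}(K_j)
\xrightarrow{\;y_{j+1}\;}H^{w+p}(K_j).\]
It shows that $H^w(K_{j+1})$ vanishes for $w<W-p(j+1)$. For $w=W-p(j+1)$
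it identifies this module with the kernel of a nilpotent endomorphism of
$H^{W-pj}(K_j)$, and the claim follows. Taking $j=c$, we see that the
fibre at the generic point of $Y$ has cohomology in weight $W-pc$. By
semicontinuity so does the fibre at every point of $Y$.
\bigskip

We now introduce the algebra
\[A=A(V)=k[x_1,\ldots,x_n]/(x_1^p,\ldots,x_n^p),\]
which does not depend on the choice of coordinates on $V$. Every
quadratic form $Q$ satisfies $Q^p=0$ in $A$. Let
$E=A\otimes\bigwedge(\theta_1,\ldots,\theta_r)$, where each $x_j$ has
weight 1 and each $\theta_i$ has weight $p-2$. We write $\theta_i$ also
for left multiplication by $\theta_i$, and $\iota_i$ for the odd
derivation with $\iota_i(\theta_j)=\delta_{ij}$. For $t\in k^r$ we define
\[\partial_t=\sum_{i=1}^r\left(Q_i\theta_i+t_iQ_i^{p-1}\iota_i\right).\]
Each term increases weights by $p$, and $\partial_t^2=\sum t_iQ_i^p=0$.
Let $w(\bQ,t)$ be the least weight in which $(E,\partial_t)$ has non-zero
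cohomology, and put $h(\bQ)=w(\bQ,0)$.

We first treat a single nondegenerate form. The decomposition of tensor
products used here is well known.

\begin{lemma}\label{single}
Let $u$ be a quadratic form of rank $\rho$ in $\rho$ variables. Then the
differential $u\theta+u^{p-1}\iota$ on $A\otimes\bigwedge(\theta)$ has no
cohomology in weights less than $(p-1)\rho/2$.
\end{lemma}

We regard $A$ as a graded module over $k[u]/(u^p)$, with $u$ of weight 2.
Any finite graded module over this ring is a direct sum of cyclic blocks,
uniquely up to isomorphism. A block of length $\ell$ and centre $c$ has
weights $c-\ell+1,c-\ell+3,\ldots,c+\ell-1$, and is free when $\ell=p$.
Say that a module is ``centred at $c$'' if all its non-free blocks have
centre $c$.

We claim that a tensor product of modules centred at $c$ and $c'$ is
centred at $c+c'$, where $u$ acts as $u\otimes1+1\otimes u$. We may
assume that $c=c'=0$. The product of a free module with any module has a
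filtration with free quotients, and so is free. Let $J_\ell$ be the block
of length $\ell$ and centre 0. For $1\le\ell\le p-1$ we have
\begin{equation}\label{CG}
J_2\otimes J_\ell\cong J_{\ell+1}\oplus J_{\ell-1}.
\end{equation}
To see this, note that $u^\ell$ takes the product of the two generators
to $\ell$ times the product of the two top elements. Thus there is a
block $J_{\ell+1}$. The module has at most two generators, so the rest is
a single block, and its weights are those of $J_{\ell-1}$. It follows
from (\ref{CG}) that tensoring with $J_2$ preserves the property of being
centred at 0, and that $J_\ell$ is a direct summand of
$J_2^{\otimes(\ell-1)}$. This proves the claim.

If $p$ is odd we may take $u=x_1^2+\cdots+x_\rho^2$. Under multiplication
by $x^2$, the space $k[x]/(x^p)$ is the sum of the two blocks
$1,x^2,\ldots,x^{p-1}$ and $x,x^3,\ldots,x^{p-2}$, both with centre
$(p-1)/2$. If $p=2$ we may take $u=x_1x_2+x_3x_4+\cdots$ in $A$. Here
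$k[x,y]/(x^2,y^2)$ is the sum of the free block $1,xy$ and the blocks $x$
and $y$, which have centre 1. In either case $A$ is centred at
$c=(p-1)\rho/2$.

A free block contributes nothing to the cohomology. On a block of length
$\ell\le p-1$ we have $u^{p-1}=0$. The cohomology is then spanned by the
top element, of weight $c+\ell-1$, and by $\theta$ times the generator,
of weight $c+p-1-\ell$. Both weights are at least $c$, as required.
\bigskip

This allows us to bound $w(\bQ,t)$ at a general point. For
$\lambda\in k^r$ we write
$\lambda^{(p)}=(\lambda_1^p,\ldots,\lambda_r^p)$. The map
$\lambda\mapsto\lambda^{(p)}$ is a homeomorphism for the Zariski
topology, and so preserves irreducibility and codimension.

\begin{lemma}\label{fibre}
Suppose that $B_\lambda$ has rank $\rho$ and radical $U$. Then
\[w(\bQ,\lambda^{(p)})\ge\tfrac12(p-1)\rho+h(\bQ|_U).\]
\end{lemma}

This is trivial for $\lambda=0$. Otherwise we make a linear change of the
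forms, and the dual change of the $\theta_i$, so that $Q_\lambda$ becomes
$Q_1$. This does not affect $h(\bQ|_U)$. Since
$\sum\lambda_i^py_i^p=(\sum\lambda_iy_i)^p$, the differential takes the
shape
\[\sum_i\big(Q_i\theta_i+g_i(\bQ)\iota_i\big),\]
where the $g_i(\y)$ are forms of degree $p-1$ with
$\sum y_ig_i(\y)=y_1^p$ identically. The relations among
$y_1,\ldots,y_r$ are generated by the Koszul relations. Hence
\[g_i=\delta_{i1}y_1^{p-1}+\sum_jc_{ij}y_j\]
for an alternating matrix of forms $c_{ij}$ of degree $p-2$. For $i<j$
the operator $N=c_{ij}(\bQ)\iota_i\iota_j$ has weight zero and square
zero. Conjugation by $1-N$ subtracts
$c_{ij}(\bQ)(Q_j\iota_i-Q_i\iota_j)$ from the differential. Doing this
for each $i<j$, we may replace the differential by
\[\partial=Q_1\theta_1+Q_1^{p-1}\iota_1+\sum_{i\ge2}Q_i\theta_i.\]

Write $V=V'\oplus U$, with corresponding coordinates $(\x',\x'')$. The
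restriction of $Q_1$ to $U$ vanishes if $p$ is odd, and is a sum of
squares if $p=2$. Thus in $A$ we have $Q_1=u(\x')$, where $u$ has rank
$\rho=\dim V'$. For $\ep\in k$ consider the differential
\[\partial^{\ep}=u\theta_1+u^{p-1}\iota_1
+\sum_{i\ge2}Q_i(\ep\x',\x'')\theta_i.\]
When $\ep\ne0$, the automorphism
\[\x'\mapsto\ep\x',\qquad\theta_1\mapsto\ep^{p-2}\theta_1,\qquad
\theta_i\mapsto\ep^p\theta_i\quad(i\ge2)\]
conjugates $\partial$ into $\ep^p\partial^\ep$. By semicontinuity,
$\partial^0$ therefore has cohomology in every weight in which $\partial$
does. However $(E,\partial^0)$ is the tensor product of the complex in
Lemma \ref{single} with the complex
\[\Big(A(U)\otimes\textstyle\bigwedge(\theta_2,\ldots,\theta_r),\;
\sum_{i\ge2}(Q_i|_U)\theta_i\Big).\]
Since $Q_1$ vanishes in $A(U)$, the cohomology of this second factor
begins in weight $h(\bQ|_U)$. The lemma now follows from the K\"unneth
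formula.
\bigskip

It remains to understand the fibre at the origin.

\begin{lemma}\label{origin}
For every system $\bQ$ we have $h(\bQ)\ge(p-2)\tau(\bQ)$.
\end{lemma}

There is nothing to prove if $p=2$. For odd $p$ we use induction on
$\dim V$. Write $h=h(\bQ)$ and $\tau=\tau(\bQ)$, and suppose that
$h<(p-2)\tau$. We can choose a non-zero cohomology class for $\partial_0$
of weight $h$ which is homogeneous in the $\theta_i$, of degree $a$ say.
Then $(p-2)a\le h$, so that $a<\tau$.

Now treat $t_1,\ldots,t_r$ as indeterminates, and let $K=E\otimes k[t]$,
with differential $\partial_t$. This has a second grading, which we call
the level, in which the $x_j$, $\theta_i$ and $t_i$ have levels 0, 1 and
2 respectively. The differential increases the level by 1. Put
$K_j=K/(t_1,\ldots,t_j)K$, and consider the exact sequence
\[0\longrightarrow K_{j-1}\xrightarrow{\;t_j\;}K_{j-1}\longrightarrow K_j
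\longrightarrow0.\]
If $K_j$ has cohomology of weight $w$ and level $b$, then $K_{j-1}$ has
cohomology either of weight $w$ and level $b$, or of weight $w+p$ and
level $b-1$. We start with our class in $K_r$ and work down to $K_0=K$.
Levels are never negative, so the second case occurs at most $a$ times.
Thus $K$ has cohomology in some weight $W\le h+pa<h+p\tau$.

By Lemma \ref{acyc} there is an irreducible closed set $Y\subseteq k^r$
such that
\begin{equation}\label{small}
w(\bQ,\lambda^{(p)})+p\codim Y<h+p\tau\quad\mbox{for all }\lambda\in Y.
\end{equation}
Choose $\lambda\in Y$ for which the rank $\rho$ of $B_\lambda$ is
largest, and let $U$ be the radical. We have
\[h(\bQ|_U)\ge h-\tfrac14(p-2)\rho.\]
Indeed this is trivial if $\rho=0$, and otherwise it follows from the
induction hypothesis, (\ref{res}), and our assumption that
$h<(p-2)\tau$. Lemmas \ref{fibre} and \ref{strata} then show that the
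left side of (\ref{small}) is at least
\[\tfrac12(p-1)\rho+h-\tfrac14(p-2)\rho+p\left(\tau-\tfrac14\rho\right)
=h+p\tau.\]
This contradiction proves the lemma.

\section{Nonsingular Zeros Modulo $p$}

To bring in the Jacobian we adjoin further exterior variables
$\xi_1,\ldots,\xi_n$, each of weight $p-1$, which transform like the
$x_j$ under changes of coordinates. Put
\[E'=A\otimes\textstyle\bigwedge(\theta_1,\ldots,\theta_r,\xi_1,\ldots,\xi_n),
\qquad dQ=\displaystyle\sum_{j=1}^n\frac{\partial Q}{\partial x_j}\xi_j.\]
For a quadratic form $Q$, multiplication by $dQ$ increases weights by
$p$, has square zero, and anticommutes with $\partial_t$. Hence
\[\partial_{t,\mu}=\partial_t+dQ_\mu\qquad(t,\mu\in k^r)\]
is a differential on $E'$. Let $w'(t,\mu)$ be the least weight in which
it has non-zero cohomology.

\begin{lemma}\label{fibre2}
Suppose that $B_\mu$ has rank $\rho$ and radical $U$. Then
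\[w'(t,\mu)\ge(p-1)\rho+w(\bQ|_U,t).\]
\end{lemma}

As before write $V=V'\oplus U$, with coordinates $(\x',\x'')$, and split
the new variables accordingly as $(\xi',\xi'')$. Then
\[dQ_\mu=\sum_{j\le\rho}\ell_j(\x')\xi_j,\]
where the $\ell_j$ form a basis for the linear forms on $V'$. The
substitution $\x'\mapsto\ep\x'$, $\xi'\mapsto\ep^{-1}\xi'$ fixes
$dQ_\mu$, and replaces each $Q_i$ occurring in $\partial_t$ by
$Q_i(\ep\x',\x'')$. By semicontinuity it suffices to consider the
resulting differential with $\ep=0$.

The complex is then a tensor product. One factor is the complex defining
$w(\bQ|_U,t)$, and another is $\bigwedge(\xi'')$ with zero differential.
The remaining $\rho$ factors have the form
$k[\ell]/(\ell^p)\otimes\bigwedge(\xi)$, with differential $\ell\xi$. The
cohomology of such a factor is spanned by $\ell^{p-1}$ and $\xi$, both of
weight $p-1$. The lemma follows.
\bigskip

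We can now prove the key non-vanishing statement.

\begin{lemma}\label{key}
If $\bQ$ is robust then
\[(Q_1\cdots Q_r)^{p-1}\,dQ_1\cdots dQ_r\ne0\quad\mbox{in }E'.\]
\end{lemma}

Among the non-zero products
\[\omega=\prod_{i=1}^rQ_i^{a_i}(dQ_i)^{b_i}\qquad
(0\le a_i\le p-1,\;\;0\le b_i\le1)\]
choose one whose weight $W=\sum(2a_i+pb_i)$ is largest. We must show that
$W\ge(3p-2)r$, since this forces $a_i=p-1$ and $b_i=1$ for every $i$.

By maximality $\omega$ is annihilated by each $Q_i$ and each $dQ_i$. It
does not involve the $\theta_i$, and so it is a cocycle in
$E'\otimes k[t,\mu]$, where $t$ and $\mu$ are now indeterminates. It is
not a coboundary, because every coboundary vanishes when $t$, $\mu$ and
the $\theta_i$ are set equal to zero. Lemma \ref{acyc} therefore provides
an irreducible closed set $Y\subseteq k^{2r}$ such that
\begin{equation}\label{W}
W\ge w'(\lambda^{(p)},\mu)+p\codim Y\quad\mbox{for all }
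(\lambda,\mu)\in Y.
\end{equation}

Let $Y_1\subseteq k^r$ be the closure of the projection of $Y$ onto the
$\mu$-coordinates, and let $\rho$ be the largest rank of $B_\mu$ on
$Y_1$. This rank is attained on a dense open subset of $Y_1$, and hence
at some $\mu$ in the projection itself. Fix such a $\mu$, and let $U$ be
the radical of $B_\mu$. We set $\tau'=\tau(\bQ|_U)$. Since $\tau(\bQ)=r$,
Lemma \ref{strata} and (\ref{res}) give
\[\codim Y_1\ge r-\tfrac14\rho,\qquad\tau'\ge r-\tfrac14\rho.\]
Let $Y_2\subseteq k^r$ be an irreducible component of the fibre of $Y$
above $\mu$. Then $\dim Y_2\ge\dim Y-\dim Y_1$, so that
\[\codim Y\ge\codim Y_1+\codim Y_2.\]
Choose $\lambda\in Y_2$ for which the rank $\sigma$ of $B_\lambda|_U$ is
largest. Applying Lemma \ref{strata} to $\bQ|_U$ we obtain
$\codim Y_2\ge\tau'-\sigma/4$. On the other hand Lemmas \ref{fibre2},
\ref{fibre} and \ref{origin}, together with (\ref{res}), show that
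\[w'(\lambda^{(p)},\mu)\ge(p-1)\rho+\tfrac12(p-1)\sigma
+(p-2)\left(\tau'-\tfrac14\sigma\right).\]
When we insert these bounds into (\ref{W}) the terms in $\sigma$ cancel,
leaving
\begin{eqnarray*}
W&\ge&(p-1)\rho+2(p-1)\tau'+p\left(r-\tfrac14\rho\right)\\
&\ge&(3p-2)r+\tfrac14(p-2)\rho\\
&\ge&(3p-2)r.
\end{eqnarray*}
This proves Lemma \ref{key}.
\bigskip

We turn to Theorem \ref{ff}. Let $Q_i$ be the quadratic part of $f_i$.
The coefficients of $dQ_1\cdots dQ_r$ are the $r\times r$ minors of the
Jacobian matrix of $\bQ$. By Lemma \ref{key} there is such a minor,
$\Delta_0$ say, for which $\Delta_0(Q_1\cdots Q_r)^{p-1}$ contains a
monomial with all its exponents less than $p$. Let $\Delta$ be the
corresponding minor for $f_1,\ldots,f_r$, and put
\[P(\x)=\Delta(\x)\prod_{i=1}^r\left(1-f_i(\x)^{p-1}\right).\]
Any $\x\in\F_p^n$ with $P(\x)\ne0$ is a nonsingular common zero of the
$f_i$.

The polynomial $P$ has degree $D=(2p-1)r$, and its leading form is
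$\pm\Delta_0(Q_1\cdots Q_r)^{p-1}$. We reduce $P$ using the relations
$x_j^p=x_j$. Each use of a relation lowers the degree of a monomial, so
the monomial of degree $D$ found above survives. Thus the reduced
polynomial is non-zero, and has degree at most $D$. If its
lexicographically leading monomial is $x_1^{a_1}\cdots x_n^{a_n}$, then
it is non-zero at no fewer than $\prod(p-a_j)$ points of $\F_p^n$, as one
sees by choosing $x_n,x_{n-1},\ldots,x_1$ in turn. By concavity of the
logarithm we have $1-a/p\ge p^{-a/(p-1)}$ for $0\le a\le p-1$. The number
of points with $P(\x)\ne0$ is therefore at least
\[p^{n-D/(p-1)}\ge p^{n-3r},\]
and Theorem \ref{ff} is proved.

\section{Completion of the Proof}

For the induction it is best to allow values in a finite abelian group
$G$. By a quadratic polynomial with coefficients in $G$ we mean an
expression
\[f(\x)=\sum_{j\le l}g_{jl}x_jx_l+\sum_jg_jx_j+g_0\qquad
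(g_{jl},g_j,g_0\in G),\]
to be evaluated at $\x\in\Z^n$.

\begin{lemma}\label{group}
Let $G$ be a finite abelian $p$-group, and put $c=9$ if $p$ is odd, and
$c=10$ if $p=2$. If $f$ is a quadratic polynomial with coefficients in
$G$, with $g_0=0$, then its zeros have density at least $(\#G)^{-c}$.
\end{lemma}

Theorem \ref{main} follows at once. We translate the given solution to
the origin, and apply the lemma to each primary component of
$\bigoplus_i\Z/m_i\Z$. The densities for different primes multiply, by
the Chinese Remainder Theorem.

We prove the lemma by induction on $\#G$, the trivial group being
immediate. Let $r$ now denote the dimension of $G/pG$ over $\F_p$. Choose
a surjection $\pi:\Z_p^r\rightarrow G$, and lift the coefficients of $f$
to obtain polynomials $F_1,\ldots,F_r\in\Z_p[\x]$ with no constant terms.
The map $\pi$ identifies $\F_p^r$ with $G/pG$. Write the reduction of
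$F_i$ modulo $p$ as $Q_i+L_i$, where $Q_i$ is a quadratic form and $L_i$
is a linear form.

Suppose first that $\bQ$ is robust. By Theorem \ref{ff}, a proportion at
least $p^{-3r}$ of the residue classes $\x_0$ modulo $p$ are nonsingular
zeros of $F=(F_1,\ldots,F_r)$. By Hensel's lemma, $F$ takes the uniform
distribution on any such class $\x_0+p\Z_p^n$ to the uniform distribution
on $p\Z_p^r$. Hence $f$ is uniformly distributed over $pG$ on that class.
Since $p^r\le\#G$, the zeros of $f$ have density at least
\[\frac{p^{-3r}}{\#(pG)}=\frac{p^{-2r}}{\#G}\ge(\#G)^{-3},\]
which is more than enough.

If $\bQ$ is not robust, Lemma \ref{descent} gives a null pair
$(\Lambda,U)$ over $\F_p$, with $\dim\Lambda=s\ge1$ and $\codim U<8s$.
When $p$ is odd, the forms $Q_\lambda$ with $\lambda\in\Lambda$ vanish
identically on $U$. When $p=2$, each of them restricts to the square of a
linear form on $U$, so they vanish identically after at most $s$ more
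linear conditions are imposed. At most $s$ further conditions make the
linear forms $\sum\lambda_iL_i$ vanish for all $\lambda\in\Lambda$. We
thus obtain a subspace $U'\subseteq\F_p^n$, of codimension less than
$cs$, on which $\sum\lambda_i(Q_i+L_i)$ is the zero polynomial for every
$\lambda\in\Lambda$.

Let $\Gamma\subseteq\Z^n$ be the lattice of vectors whose reductions lie
in $U'$. We may view $\Lambda$ as a space of homomorphisms
$G\rightarrow\F_p$, and their common kernel $G'$ has index $p^s$ in $G$.
When written in terms of a basis of $\Gamma$, the restriction of $f$ to
$\Gamma$ is a quadratic polynomial with no constant term, all of whose
coefficients lie in $G'$. By the induction hypothesis, the zeros of $f$
lying in $\Gamma$ have density in $\Z^n$ at least
\[[\Z^n:\Gamma]^{-1}(\#G')^{-c}\ge p^{-cs}\left(p^{-s}\#G\right)^{-c}
=(\#G)^{-c}.\]
This establishes Lemma \ref{group}, and with it Theorem \ref{main}.
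\bigskip

For Corollary \ref{ring} we compose the given polynomials with an
additive surjection $\Z^N\rightarrow R^n$, and write the additive group
of $R^r$ as a direct sum of cyclic groups. This produces a soluble system
of the form (\ref{cong}), with $M=(\#R)^r$. The density of its solutions
is the proportion of common zeros in $R^n$, and the corollary follows.
\bigskip

Finally we justify the remarks made after Corollary \ref{ring}. Let $K$
be a finite extension of $\Q_p$, with ring of integers $\mathcal{O}$,
uniformizer $\varpi$, and residue field of size $q$. Suppose that
$Q_1,\ldots,Q_r\in\mathcal{O}[\x]$ are quadratic forms with no
non-trivial common zero over $K$. By compactness there is an integer
$e\ge1$ such that they have no primitive common zero modulo $\varpi^e$.
Then, for any $j\ge1$, every common zero modulo $\varpi^{2j+e}$ is
divisible by $\varpi^j$. Corollary \ref{ring}, with
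$R=\mathcal{O}/\varpi^{2j+e}$, therefore gives
\[q^{-nj}\ge q^{-10r(2j+e)}.\]
Letting $j$ tend to infinity we deduce that $n\le20r$.

The theorem of Kim and Yeon \cite{KY} shows that $r$ rational quadratic
forms in $n\ge4r+1$ variables, which define a smooth complete
intersection of codimension $r$, have a non-trivial rational zero if they
have one over $\R$ and over every $\Q_p$. For $n>20r$ the $p$-adic
conditions are automatic, so such a variety has a rational point if and
only if it has a real point.

\end{document}
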